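\documentclass[3p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{frontmatter}

\title{Complete minimal hypersurfaces whose Gauss map omits a neighbourhood of a half-equator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that a complete immersed minimal hypersurface of $\R^{n+1}$ is a hyperplane if its Gauss map omits a neighbourhood of a closed half-equator. This holds in every dimension, and needs no embeddedness, properness, stability, volume growth or Poincar\'e inequality. We then derive a curvature estimate of Osserman type on intrinsic balls, valid for any constant mean curvature. It follows that the closure of the Gauss image of a complete nonflat hypersurface of constant mean curvature meets every closed half-equator.
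\end{abstract}

\begin{keyword}
minimal hypersurface\sep Gauss map\sep Bernstein theorem\sep half-equator\sep curvature estimate
\MSC[2020] 53A10, 53C24, 53C42
\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $X:M\to\R^{n+1}$, $n\geq2$, be an immersion of a connected $n$-manifold with a global unit normal $\nu$ and second fundamental form $\mathbf B$. If its mean curvature $H$ is constant, then the Gauss map $\nu:M\to\Sp^n$ is harmonic:
\begin{align}\label{eq:gauss}
\Delta\nu+\abs{\mathbf B}^2\nu=0.
\end{align}
If $H=0$, the coordinate functions of $X$ are harmonic too. A basic problem is to decide which sets the Gauss map of a complete nonflat minimal hypersurface can omit.

For surfaces the answer is classical. Osserman \cite{Oss59} proved Nirenberg's conjecture that the Gauss image is dense, and in \cite{Oss60} he gave a local version in the form of a curvature estimate. Xavier \cite{Xav81} and Fujimoto \cite{Fuj88} reduced the number of omitted points to six and to four. These theorems assume only completeness, and their proofs use the Weierstrass representation. Yau's problem list \cite{Yau82} asks for counterparts in higher dimensions.

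When $n\geq3$ the Gauss image need not be dense, as the product of a catenoid with $\R^{n-2}$ shows. Moser \cite{Mos61} proved that an entire minimal graph of bounded slope is flat; see \cite{EH90} for an extension. Equivalently, a complete minimal hypersurface is flat if its Gauss image lies in a compact subset of an open hemisphere. Compactness is needed for $n\geq8$, by the examples of Bombieri--De Giorgi--Giusti \cite{BDG69}.

The results known to us that go beyond a hemisphere require further global control of $M$. Solomon \cite{Sol84} treated area-minimizing hypersurfaces with vanishing first Betti number whose Gauss map omits a neighbourhood of a great $(n-2)$-sphere. He relied on the Harnack inequality of Bombieri--Giusti \cite{BG72}. Jost--Xin--Yang \cite{JXY12} introduced the closed half-equator
\begin{align*}
\overline{\Sp}^{n-1}_+=\set{x\in\Sp^n:\ x_n=0,\ x_{n+1}\geq0},
\end{align*}
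whose complement is a maximal open convex supporting set. They proved that a complete minimal hypersurface whose Gauss map omits a neighbourhood of $\overline{\Sp}^{n-1}_+$ is flat, provided that it is embedded, has Euclidean volume growth and satisfies a Neumann--Poincar\'e inequality. We also recall a preprint of Q.~Ding that dispenses with the Poincar\'e inequality but keeps the other two hypotheses; we quote it from memory and do not use it. The stable Bernstein theorems surveyed in \cite{Cho25} do not apply, since the condition on the Gauss image does not give a positive Jacobi field.

Our main result removes all of the additional hypotheses.

\begin{theorem}\label{thm:main}
Let $X:M^n\to\R^{n+1}$ be a complete minimal immersion. If its Gauss map omits a neighbourhood of a closed half-equator, then $M$ is a hyperplane.
\end{theorem}

As far as we know, this was open for every $n\geq3$, even for properly embedded hypersurfaces. We shall prove a stronger statement. Put $r=(\nu_n^2+\nu_{n+1}^2)^{1/2}$. If $r>0$ on $M$, a \emph{longitude} is a smooth function $\varphi:M\to\R$ such that
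\begin{align*}
(\nu_n,\nu_{n+1})=r(\sin\varphi,\cos\varphi).
\end{align*}
If $\nu$ omits $\overline{\Sp}^{n-1}_+$, there is a longitude with values in $(0,2\pi)$.

\begin{theorem}\label{thm:longitude}
Let $X:M^n\to\R^{n+1}$ be a complete minimal immersion with $\inf_Mr>0$. If $M$ has a longitude that is bounded above or bounded below, then $M$ is a hyperplane.
\end{theorem}

Neither the bound on $r$ nor the bound on $\varphi$ can be dropped, see Examples \ref{eg:rot} and \ref{eg:bdg}.

We take the plan of the proof from the work of Qiu--Sun \cite{QS19} on self-shrinking surfaces in $\R^4$ whose complex phase map omits a half great circle. They observe that the longitude of the phase map solves $\Div(r^2e^{-\abs{X}^2/4}\nabla\varphi)=0$, show that it is constant, and so reduce to the case of a hemisphere. The use of longitudes goes back to \cite{Sol84,JXY12}; see also \cite{DXY16}. In \cite{QS19} constancy follows from a cutoff argument, because a proper shrinker has finite Gaussian area. In our setting the equation is $\Div(r^2\nabla\varphi)=0$, and no volume bound is available.

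What replaces it is a fibration. When $\inf r>0$, the hypersurface is a family of plane curves, parametrized by $\R^{n-1}$ and moving with bounded speed, and $\varphi$ measures the tangent angle of these curves. We show that if $\varphi$ is close to its infimum along a single arc of one curve, then $M$ is a graph near the middle of the arc, at a scale comparable to its length. So if this graphical region ends near one curve, it must end near all neighbouring curves. A boundary of that size is detected by the maximum principle, and this leads to a contradiction.

The same rigidity gives a local estimate, in the spirit of \cite{Oss60}. We write $B_R(p)$ for an intrinsic ball.

\begin{theorem}\label{thm:curv}
Let $X:M^n\to\R^{n+1}$ have constant mean curvature, and let $\overline{B}_R(p)$ be compact. Suppose that $r\geq\delta>0$ and that $M$ has a longitude of oscillation at most $\Theta$. Then
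\begin{align*}
\abs{\mathbf B}(p)\leq\frac{C(n,\delta,\Theta)}{R}.
\end{align*}
\end{theorem}

In particular, Theorem \ref{thm:main} holds for any constant mean curvature (Corollary \ref{cor:cmc}). For surfaces with Gauss image in a hemisphere, compare Hoffman--Osserman--Schoen \cite{HOS82}.

Section 2 sets up the fibration and collects the elliptic estimates we need. Section 3 proves the estimate along a single fibre (Proposition \ref{prop:fibre}). In Section 4 we prove Theorems \ref{thm:longitude} and \ref{thm:main} and give the examples. Section 5 treats constant mean curvature.

\section{Preliminaries}

We write points of $\R^{n+1}=\R^{n-1}\times\R\times\R$ as $(y,s,h)$, and use the same letters for the corresponding functions on $M$. Thus $\nu_n$ and $\nu_{n+1}$ are the components of $\nu$ in the directions of $s$ and $h$. A rotation of the $(s,h)$-plane adds a constant to $\varphi$, and the reflection $s\mapsto-s$ changes its sign. Put $\pi=(y,s):M\to\R^n$. For a tangent vector $v$ we have
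\begin{align}\label{eq:proj}
\abs{\nu_{n+1}}\abs{v}\leq\abs{d\pi(v)}\leq\abs{v}.
\end{align}

\begin{lem}\label{lem:eq}
If $H$ is constant and $r>0$, then every longitude satisfies
\begin{align}\label{eq:long}
\Div\left(r^2\nabla\varphi\right)=0.
\end{align}
If moreover $M$ is complete, $r\geq\delta>0$ and $\varphi$ is constant, then $M$ is a hyperplane.
\end{lem}

\begin{proof}
We have $r^2\nabla\varphi=\nu_{n+1}\nabla\nu_n-\nu_n\nabla\nu_{n+1}$, so \eqref{eq:long} follows from \eqref{eq:gauss}.

If $\varphi$ is constant, rotate so that $\varphi=0$. Then $\nu_{n+1}\geq\delta$. By \eqref{eq:proj} and completeness, $\pi$ is a covering map. Hence $M$ is the graph of a function $u:\R^n\to\R$ with bounded gradient. Integrating $\Div(Du/\sqrt{1+\abs{Du}^2})=\pm H$ over a ball of radius $R$ gives $\abs{H}\leq n/R$. So $H=0$, and $u$ is affine by Moser's theorem \cite{Mos61}.
\end{proof}

From here to the end of the proof of Proposition \ref{prop:step} we assume that
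\begin{align}\label{eq:standing}
n\geq3,\qquad M\text{ is complete, minimal and simply connected},\qquad r\geq\delta,\qquad\varphi>0,
\end{align}
where $0<\delta\leq1$. These assumptions are invariant under translations and dilations. Unless stated otherwise, constants depend only on $n$ and $\delta$.

The vector field $T=(0,\cos\varphi,-\sin\varphi)$ has unit length and is tangent to $M$. It satisfies $Ty=0$ and $Ts=\cos\varphi$. We call its complete integral curves \emph{fibres}.

\begin{lem}\label{lem:fibration}
For $\xi\in\R^{n-1}$ we have $\abs{\nabla(\xi\cdot y)}\geq\delta\abs{\xi}$. If $\gamma:\R\to M$ is a fibre on which $y=0$, then there is a diffeomorphism $F:\R^{n-1}\times\R\to M$ with
\begin{align*}
y(F(\xi,t))=\xi,\qquad\dist\left(F(\xi,t),\gamma(t)\right)\leq\abs{\xi}/\delta.
\end{align*}
\end{lem}

\begin{proof}
Regarding $\xi$ as a vector in $\R^{n+1}$, we have $\abs{\nabla(\xi\cdot y)}^2=\abs{\xi}^2-\langle\xi,\nu\rangle^2\geq r^2\abs{\xi}^2$. So $y$ is a submersion, and the vector field $\tilde\xi\perp T$ with $dy(\tilde\xi)=\xi$ has length at most $\abs{\xi}/\delta$. By completeness its flow exists for all time.

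Sending $(\xi,q)$ to the image of $q$ under the time one flow of $\tilde\xi$ defines a diffeomorphism $\R^{n-1}\times y^{-1}(0)\to M$. Its inverse is obtained by flowing back. Thus $y^{-1}(0)$ is a connected and simply connected curve, so $\gamma$ parametrizes it bijectively.
\end{proof}

We measure the size of graphical regions by
\begin{align*}
\rho(p)=\dist(p,Z),\qquad\text{where}\quad Z=\set{\varphi\geq1}.
\end{align*}
If $Z$ is empty, $\rho\equiv\infty$. Otherwise $\rho$ is $1$-Lipschitz. On $M\setminus Z$ we have $\cos\varphi>1/2$, and hence $\nu_{n+1}>\delta/2$. So $\pi$ is a local diffeomorphism there. A \emph{lift} will always mean a lift through $\pi$ to $M\setminus Z$. A lift of a path is determined by its initial point. We write $D_R(x)$ for a Euclidean ball in $\R^n$.

\begin{lem}\label{lem:chart}
For $p\notin Z$ there is a smooth $(2/\delta)$-Lipschitz map
\begin{align*}
\sigma_p:D_{\delta\rho(p)/2}(\pi(p))\to M\setminus Z,\qquad\pi\circ\sigma_p=\mathrm{id},\quad\sigma_p(\pi(p))=p.
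\end{align*}
There is a constant $C_0\geq1$ with the following property. For every finite $R\leq\rho(p)$, the set $\sigma_p(\overline D_{\delta R/4}(\pi(p)))$ contains $\overline B_{\delta R/4}(p)$, has volume at most $C_0R^n$, and on it
\begin{align}\label{eq:harnack}
\varphi\leq C_0\,\varphi(p).
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:proj}, lifting a path multiplies its length by at most $2/\delta$. Since $M$ is complete, every path from $\pi(p)$ of length less than $\delta\rho(p)/2$ lifts to a path from $p$. Lifting radial segments defines $\sigma_p$.

A path $c$ from $p$ of length at most $\delta R/4$ avoids $Z$ and projects into $\overline D_{\delta R/4}(\pi(p))$. So $c=\sigma_p\circ\pi\circ c$, which gives the inclusion.

In the chart $\sigma_p$, and in any chart given by a local inverse of $\pi$ on $M\setminus Z$, the metric satisfies
\begin{align}\label{eq:elliptic}
\tfrac{\delta^2}{4}I\leq(g^{ij})\leq I.
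\end{align}
This gives the volume bound. It also shows that \eqref{eq:long} is a uniformly elliptic equation in divergence form on $D_{\delta R/2}(\pi(p))$. Moser's Harnack inequality \cite{Mos61} now gives \eqref{eq:harnack}.
\end{proof}

The last estimate of this section holds whether or not $M$ is a graph near the point.

\begin{lem}\label{lem:mean}
For $0<\tau<2$ and $q\in M$,
\begin{align*}
\varphi(q)^\tau\leq C(n,\delta,\tau)\int_{B_1(q)}\varphi^\tau.
\end{align*}
\end{lem}

\begin{proof}
The Michael--Simon inequality \cite{MS73} gives $\|f\|_{2n/(n-2)}\leq C(n)\|\nabla f\|_2$ for compactly supported Lipschitz functions on $M$. Let $S(t)$ be the maximum of $\varphi$ on $\overline B_t(q)$. Moser's iteration for \eqref{eq:long}, with cutoffs depending on the distance to $q$, yields
\begin{align*}
S(t)^2\leq C(t'-t)^{-n}\int_{B_{t'}(q)}\varphi^2,\qquad0\leq t<t'\leq1.
\end{align*}
Estimating $\varphi^2\leq S(t')^{2-\tau}\varphi^\tau$ and using Young's inequality, we get
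\begin{align*}
S(t)\leq\tfrac12S(t')+C(n,\delta,\tau)(t'-t)^{-n/\tau}\Big(\int_{B_1(q)}\varphi^\tau\Big)^{1/\tau}.
\end{align*}
Iterate along $t_j=1-\theta^j$, where $\theta\in(0,1)$ and $\theta^{-n/\tau}<2$. Since $S(1)<\infty$, the lemma follows.
\end{proof}

\section{Every fibre of small longitude lies in a large graph}

In this section we show that information along one curve controls a full neighbourhood of it. The cutoff function below is of the kind used by Fabes--Stroock \cite{FS84} to prove doubling for adjoint solutions. The fibration is what allows us to give it compact support.

\begin{prop}\label{prop:fibre}
There are constants $\eps_1,c_1\in(0,1)$ with the following property. If $\gamma$ is a fibre and $\varphi\leq\eps_1$ on $\gamma([-\ell,\ell])$, then
\begin{align*}
\rho(\gamma(t))\geq c_1(\ell-\abs{t}),\qquad\abs{t}\leq\ell.
\end{align*}
\end{prop}

\begin{proof}
We may assume that $Z\neq\emptyset$. Fix
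\begin{align*}
a=\frac{\delta^2}{16},\qquad\kappa=\frac{\delta a}{6},\qquad\Lambda=\frac6\delta+\frac6\kappa+1,\qquad c_1=\frac1{2\Lambda},
\end{align*}
and an integer $N\geq3$ with $(N-1)\delta^2a^2\geq18n+1$. The number $\eps_1<1$ will be chosen at the end, and the constants $C$ do not depend on it. Suppose that the conclusion fails.

\smallskip
\emph{Step 1. Choice of scale.} The function $\rho(\gamma(t))/(\ell-\abs{t})$ tends to infinity at $\pm\ell$. So it attains its minimum at some $t_0\in(-\ell,\ell)$. With $d=\rho(\gamma(t_0))$ we have $\ell-\abs{t_0}>2\Lambda d$. For $\abs{t-t_0}\leq\Lambda d$ it follows that $\ell-\abs{t}\geq(\ell-\abs{t_0})/2$, and so $\rho(\gamma(t))\geq d/2$ by minimality. After translating, dilating and shifting the parameter, we have
\begin{align}\label{eq:normal}
X(\gamma(0))=0,\qquad\rho(\gamma(0))=1,\qquad\rho\geq\tfrac12\ \text{ and }\ \varphi\leq\eps_1\ \text{ on }\gamma([-\Lambda,\Lambda]).
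\end{align}

With $F$ as in Lemma \ref{lem:fibration}, put
\begin{align*}
U=F\left(\R^{n-1}\times[-\Lambda,\Lambda]\right),\qquad U_0=U\cap\set{\abs{y}\leq a}.
\end{align*}
Every point of $U_0$ is within distance $\delta/16$ of $\gamma([-\Lambda,\Lambda])$. Hence $U_0$ is covered by a bounded number of closed balls of radius $\delta/8$ centred on this arc. Lemma \ref{lem:chart} with $R=1/2$ gives
\begin{align}\label{eq:tube}
\mathrm{vol}(U_0)\leq C,\qquad\varphi\leq C_0\eps_1\ \text{ on }U_0.
\end{align}

\smallskip
\emph{Step 2. A cutoff that is subharmonic outside $U_0$.} Let $Q=\abs{y}^2+\kappa^2s^2$. Since $Ts\geq1/2$ on the arc, $\abs{s(\gamma(\pm\Lambda))}\geq\Lambda/2$. At a point of $\partial U$ with $\abs{y}\leq3$ we therefore have
\begin{align*}
\abs{s}\geq\frac\Lambda2-\frac3\delta>\frac3\kappa.
\end{align*}
Thus $Q>9$ on all of $\partial U$. Also $U\cap\set{\abs{y}\leq3}$ is compact. So the function
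\begin{align*}
\eta=\max\set{9-Q,0}\ \text{ on }U,\qquad\eta=0\ \text{ on }M\setminus U
\end{align*}
is Lipschitz with compact support, and $\eta^N\in C^2(M)$.

On the support of $\eta$ we have $\abs{y}\leq3$ and $\kappa\abs{s}\leq3$. As $y$ and $s$ are harmonic, $0\leq\Delta Q\leq2n$. Moreover $\abs{\nabla Q}\leq12$ there. If in addition $\abs{y}\geq a$, Lemma \ref{lem:fibration} gives
\begin{align*}
\abs{\nabla Q}\geq2\delta\abs{y}-2\kappa^2\abs{s}\geq2\delta a-6\kappa=\delta a.
\end{align*}
Where $\eta>0$,
\begin{align*}
\Delta\eta^N=N\eta^{N-2}\left((N-1)\abs{\nabla Q}^2-\eta\Delta Q\right).
\end{align*}
By the choice of $N$, this is at least $\eta^{N-2}$ outside $U_0$. On $U_0$ it is bounded below. Hence
\begin{align}\label{eq:cutoff}
\eta^{N-2}\leq\Delta\eta^N+C\mathbf 1_{U_0}\qquad\text{on }M.
\end{align}

\smallskip
\emph{Step 3. An integral estimate.} Put $\tau=\delta^2/(576N^2)$ and
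\begin{align*}
I=\int_M\varphi^\tau\eta^{N-2},\qquad J=\int_M\varphi^{\tau-2}\abs{\nabla\varphi}^2\eta^N.
\end{align*}
Both integrals are finite. Testing \eqref{eq:long} with $\varphi^{\tau-1}\eta^N$ gives
\begin{align*}
(1-\tau)\int_Mr^2\varphi^{\tau-2}\abs{\nabla\varphi}^2\eta^N=N\int_Mr^2\varphi^{\tau-1}\eta^{N-1}\langle\nabla\varphi,\nabla\eta\rangle.
\end{align*}
So $\frac12\delta^2J\leq12N\sqrt{IJ}$, that is, $\sqrt J\leq24N\delta^{-2}\sqrt I$. Now multiply \eqref{eq:cutoff} by $\varphi^\tau$, integrate by parts and use \eqref{eq:tube}:
\begin{align*}
I\leq12N\tau\sqrt{IJ}+C\eps_1^\tau\leq288N^2\delta^{-2}\tau I+C\eps_1^\tau=\tfrac12I+C\eps_1^\tau.
\end{align*}
Therefore $I\leq C\eps_1^\tau$.

Along a path of length at most $2$ from $\gamma(0)$ we have $Q\leq\abs{X}^2\leq4$. Such a path cannot meet $\partial U$, so $\eta\geq5$ on $B_2(\gamma(0))$. By \eqref{eq:normal} there is a point $q\in Z$ at distance $1$ from $\gamma(0)$. Lemma \ref{lem:mean} gives
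\begin{align*}
1\leq\varphi(q)^\tau\leq C\int_{B_1(q)}\varphi^\tau\leq CI\leq C\eps_1^\tau.
\end{align*}
This is false once $\eps_1$ is small enough.
\end{proof}

\section{Minimal hypersurfaces}

Put $G=\nu_n=r\sin\varphi$. By \eqref{eq:gauss},
\begin{align}\label{eq:G}
\tfrac\delta2\varphi\leq G\leq\varphi\quad\text{and}\quad\Delta G\leq0\qquad\text{on }M\setminus Z.
\end{align}
The next proposition says that from a point of small longitude one can decrease $G+\mu\rho^\beta$ by a definite amount.

\begin{prop}\label{prop:step}
There are constants $\eps_2,\beta,\omega\in(0,1)$ and $K_2>1$ with the following property. Suppose that $Z\neq\emptyset$, $\varphi(p)\leq\eps_2$ and $\mu>0$. Then there is a point $p'\notin Z$ with $\dist(p,p')\leq K_2\rho(p)$ and
\begin{align}\label{eq:step}
G(p')+\mu\rho(p')^\beta\leq G(p)+\Big(1-\frac\omega4\Big)\mu\rho(p)^\beta.
\end{align}
\end{prop}

\begin{proof}
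Since $\mu$ is arbitrary, we may translate and dilate so that $X(p)=0$ and $\rho(p)=1$. Fix
\begin{gather*}
a_0=\frac\delta8,\qquad a_1=\frac{c_1\delta a_0}{8},\qquad L=\frac3{c_1\delta},\\
K_0=\frac2{c_1},\qquad K_1=K_0+L+1,\qquad K_2=2K_1+2.
\end{gather*}
We use a parameter $\lambda\in(0,c_1a_0/2)$. The constants will be chosen in the order $\omega,\beta,\lambda,\eps_2$.

By Proposition \ref{prop:fibre}, the fibre through $p$ contains a point with $\varphi>\eps_1$ within arc length $K_0$ of $p$. We assume that it lies in the direction of $T$. In the other case the argument is the same with $-s$ and $-T$ in place of $s$ and $T$, the functions $\varphi$ and $G$ being kept.

\smallskip
\emph{Step 1. Following the nearby fibres.} By Lemma \ref{lem:chart}, on the set $\sigma_p(\set{\abs{y}\leq a_0,\abs{s}\leq a_0})$ we have
\begin{align*}
\dist(\cdot,p)\leq\tfrac12,\qquad\rho\geq\tfrac12,\qquad\varphi\leq C_0\eps_2.
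\end{align*}
For $\abs{\xi}<a_0$, let $s\mapsto\Gamma(\xi,s)$ be the maximal lift of the line $s\mapsto(\xi,s)$ with $\Gamma(\xi,0)=\sigma_p(\xi,0)$. It is an integral curve of $T/\cos\varphi$, so it runs along a fibre with speed between $1$ and $2$. The map $\Gamma$ is smooth on an open subset of $\R^n$. It satisfies $\pi\circ\Gamma=\mathrm{id}$, and agrees with $\sigma_p$ for $\abs{s}\leq a_0$.

For $\abs{\xi}\leq a_1$, let $b(\xi)$ be the supremum of those $t\in[0,K_1]$ such that $\Gamma(\xi,\cdot)$ is defined on $[0,t]$ and satisfies $\rho>\lambda$ there. Then $b(\xi)\geq a_0$. By completeness $\Gamma(\xi,\cdot)$ is defined on $[-a_0,b(\xi)]$, and $\rho\geq\lambda$ along it. Moreover,
\begin{align}\label{eq:stop}
\rho\left(\Gamma(\xi,b(\xi))\right)=\lambda\qquad\text{if }b(\xi)<K_1.
\end{align}
Apply \eqref{eq:harnack} with $R=\lambda$ repeatedly along this curve, in steps of size $\delta\lambda/8$ in $s$. With
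\begin{align*}
\eps_2=C_0^{-1-\lceil8K_1/(\delta\lambda)\rceil}\eps_1
\end{align*}
we obtain $\varphi\leq\eps_1$ on $\Gamma(\set{\xi}\times[-a_0,b(\xi)])$. In particular $b(0)<K_0$. Proposition \ref{prop:fibre} applied to this arc gives
\begin{align}\label{eq:cone}
\rho(\Gamma(\xi,s))\geq c_1\min\set{a_0,\,b(\xi)-s},\qquad0\leq s\leq b(\xi).
\end{align}

\smallskip
\emph{Step 2. The fibres stop at comparable heights.} We claim that for $\abs{\xi},\abs{\xi'}\leq a_1$,
\begin{align}\label{eq:lip}
b(\xi')\geq b(\xi)-L\left(\abs{\xi-\xi'}+\lambda\right).
\end{align}
Put $e=\abs{\xi-\xi'}\leq2a_1$, and let $0\leq s\leq b(\xi)-L(e+\lambda)$. By \eqref{eq:cone} and the choice of constants,
\begin{align*}
\rho(\Gamma(\xi,s))\geq\min\Big\{c_1a_0,\ \frac3\delta(e+\lambda)\Big\}>\frac2\delta e+\lambda.
\end{align*}
So the segment from $(\xi,s)$ to $(\xi',s)$ has a lift starting at $\Gamma(\xi,s)$, and $\rho>\lambda$ at its endpoint. This endpoint depends continuously on $s$, projects to $(\xi',s)$, and equals $\sigma_p(\xi',0)$ when $s=0$. By uniqueness of lifts it is $\Gamma(\xi',s)$. This proves \eqref{eq:lip}.

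Taking $\xi'=0$ gives $b(\xi)<K_0+L<K_1$. Hence the equality in \eqref{eq:stop} holds for all $\abs{\xi}\leq a_1$. The function
\begin{align*}
\tilde b(\xi)=\inf_{\abs{\xi'}\leq a_1}\left(b(\xi')+L\abs{\xi-\xi'}\right)
\end{align*}
is Lipschitz, and $\max\set{a_0,b-L\lambda}\leq\tilde b\leq b$ by \eqref{eq:lip}. Consider the bounded open set
\begin{align*}
\Omega=\set{(\xi,s):\ \abs{\xi}<a_1,\ -a_0<s<\tilde b(\xi)},
\end{align*}
which contains the origin. The map $\Gamma$ is a chart on a neighbourhood of $\overline\Omega$, with values in $M\setminus Z$. We use it to regard $G$ and $\rho$ as functions on $\overline\Omega$. Every point of $\Gamma(\overline\Omega)$ is within distance $K_2-1$ of $p$. Together with \eqref{eq:stop}, this gives
\begin{align}\label{eq:rho}
\rho\leq K_2\ \text{ on }\overline\Omega,\qquad\rho\leq(1+2L)\lambda\ \text{ on the top face }\set{s=\tilde b(\xi)}.
\end{align}

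\smallskip
\emph{Step 3. A barrier.} The coordinates $(\xi,s)$ are harmonic. So $\Delta=g^{ij}\partial_i\partial_j$ in this chart, with $g^{ij}$ as in \eqref{eq:elliptic}. Fix an integer $m\geq8/\delta^2$, and put
\begin{align*}
\alpha=\frac{(n+2)\sqrt m}{\delta a_1},\qquad w=a_1^2-\abs{\xi}^2,\qquad f=e^{\alpha s}w^m.
\end{align*}
From $D^2f=f\,(D\log f\otimes D\log f+D^2\log f)$ we get, in $\Omega$,
\begin{align*}
\frac{w^2}{f}\Delta f&\geq\frac{\delta^2}4\left(4m^2\abs{\xi}^2+\alpha^2w^2\right)-4m\abs{\xi}^2-2mnw\\
&\geq4ma_1^2-2m(n+2)w+\frac{\delta^2\alpha^2}4w^2=\Big(2\sqrt m\,a_1-\frac{\delta\alpha}2w\Big)^2\geq0.
\end{align*}
Therefore
\begin{align*}
P=e^{-\alpha K_1}\left(a_1^{-2m}f-e^{-\alpha a_0}\right)
\end{align*}
is subharmonic in $\Omega$. It satisfies $P\leq1$ on $\overline\Omega$, and $P\leq0$ where $\abs{\xi}=a_1$ or $s=-a_0$. Its value at the origin,
\begin{align*}
\omega=e^{-\alpha K_1}\left(1-e^{-\alpha a_0}\right)\in(0,1),
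\end{align*}
does not depend on $\lambda$.

Choose $\beta\in(0,1)$ so that $(1-\omega)K_2^\beta\leq1-\omega/2$. Then choose $\lambda$ so small that $((1+2L)\lambda)^\beta\leq1/4$. This fixes $\eps_2$. The function
\begin{align*}
W=K_2^\beta-\left(K_2^\beta-\tfrac14\right)P
\end{align*}
is superharmonic. It is at least $1/4$ on the top face and at least $K_2^\beta$ on the rest of $\partial\Omega$. By \eqref{eq:rho}, $W\geq\rho^\beta$ on $\partial\Omega$. Also
\begin{align*}
W(0)=(1-\omega)K_2^\beta+\frac\omega4\leq1-\frac\omega4.
\end{align*}
By \eqref{eq:G} the function $G+\mu W$ is superharmonic, so it attains its minimum over $\overline\Omega$ at some $x'\in\partial\Omega$. The point $p'=\Gamma(x')$ satisfies \eqref{eq:step}.
\end{proof}

We now iterate this proposition, as in the proof of Ekeland's variational principle \cite{Eke74}.

\begin{proof}[Proof of Theorem \ref{thm:longitude}]
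It suffices to show that $\mathbf B\equiv0$. So we may pass to the universal cover. If $n=2$, we may replace $M$ by $M\times\R$, including the new coordinate in $y$. After a reflection and a rotation, $\inf_M\varphi=0$. If $\varphi\equiv0$, Lemma \ref{lem:eq} applies. Otherwise $\varphi>0$ by the strong maximum principle, and \eqref{eq:standing} holds. We show that this is impossible.

Suppose first that $Z=\emptyset$. Letting $R\to\infty$ in \eqref{eq:harnack} gives $\sup_M\varphi\leq C_0\varphi(p)$ for every $p$. This contradicts $\varphi>0$ and $\inf_M\varphi=0$.

Suppose next that $Z\neq\emptyset$. Choose $p_0$ with $\varphi(p_0)\leq\delta\eps_2/4$, and define $\mu>0$ by $\mu\rho(p_0)^\beta=\delta\eps_2/4$. Put $E=G+\mu\rho^\beta$. Then $p_0\notin Z$ and $E(p_0)\leq\delta\eps_2/2$. If $p_j\notin Z$ and $E(p_j)\leq\delta\eps_2/2$, then $\varphi(p_j)\leq\eps_2$ by \eqref{eq:G}. So Proposition \ref{prop:step} gives a point $p_{j+1}\notin Z$ with
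\begin{align*}
\dist(p_j,p_{j+1})\leq K_2\rho(p_j),\qquad E(p_{j+1})\leq E(p_j)-\frac{\omega\mu}4\rho(p_j)^\beta.
\end{align*}
By induction we obtain an infinite sequence.

Since $E>0$ on $M\setminus Z$, the series $\sum_j\rho(p_j)^\beta$ converges. As $\beta<1$, so does $\sum_j\rho(p_j)$. Hence $(p_j)$ is a Cauchy sequence. Its limit $p_\infty$ has $\rho(p_\infty)=0$, so $\varphi(p_\infty)\geq1$. But $\varphi(p_j)\leq\eps_2<1$ for all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Rotate so that the half-equator is $\overline{\Sp}^{n-1}_+$. It contains the sphere $\set{x_n=x_{n+1}=0}$, so $\inf_Mr>0$. There is a longitude with values in $(0,2\pi)$, and Theorem \ref{thm:longitude} applies.
\end{proof}

The first example shows that for $n\geq3$ it is not enough to omit a neighbourhood of the boundary of the half-equator. Hypersurfaces with this kind of symmetry are classical (cf.\ \cite{Ale93,BDG69}). We verify the property that we need.

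\begin{eg}\label{eg:rot}
Let $n\geq3$ and $k=n-2$. The hypersurface $\Sigma=\{\sqrt{s^2+h^2}=f(\abs{y})\}$ is minimal if
\begin{align*}
\frac{f''}{1+f'^2}+k\frac{f'}{t}=\frac1f.
\end{align*}
Take the maximal smooth solution with $f(0)=1$ and $f'(0)=0$. Since $f''>0$ at every zero of $f'$, we have $f'>0$ for $t>0$. Thus $\Sigma_t=\Sigma\cap\set{\abs{y}\leq t}$ is the part of $\Sigma$ in the ball of radius $R=\sqrt{t^2+f(t)^2}$. For $R\geq2$, the monotonicity formula and the divergence theorem give
\begin{align*}
cR^n\leq\mathrm{vol}(\Sigma_t)\leq\frac Rn\mathrm{vol}(\partial\Sigma_t)\leq CRt^kf(t).
\end{align*}
Hence $t/f\leq C$, and the same bound is obvious when $R\leq2$. By the equation, $f''<0$ wherever $kf'>t/f$. So $f'$ is bounded and $f$ is defined for all $t\geq0$.

Thus $\Sigma$ is a complete nonflat minimal hypersurface on which $r=(1+f'^2)^{-1/2}$ has a positive lower bound. On its universal cover there is a longitude, and it takes all real values.
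\end{eg}

\begin{eg}\label{eg:bdg}
For $n\geq8$ there are nonflat entire minimal graphs \cite{BDG69}. Their downward normal lies in $\set{x_{n+1}<0}$, so it omits $\overline{\Sp}^{n-1}_+$ itself. In these dimensions the neighbourhood in Theorem \ref{thm:main} cannot be dispensed with, and $\inf_Mr>0$ in Theorem \ref{thm:longitude} cannot be weakened to $r>0$. We do not know whether this weakening is possible for $3\leq n\leq7$.
\end{eg}

\section{Curvature estimate for hypersurfaces of constant mean curvature}

We use the following standard compactness property. Consider pointed immersions of constant mean curvature, with base point mapped to the origin. Suppose that $\abs{\mathbf B}\leq2$ on compact intrinsic balls about the base points, with radii tending to infinity. These balls are locally graphs of a uniform size, and Schauder estimates bound all derivatives. So a subsequence converges smoothly, in the pointed sense, to a complete immersion of constant mean curvature. No area bound is needed.

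If $r\geq\delta$ along the sequence, the same holds in the limit. Longitudes satisfy $\abs{\nabla\varphi}\leq\abs{\mathbf B}/\delta$. So, after subtracting multiples of $2\pi$, they subconverge to a longitude of the limit.

\begin{proof}[Proof of Theorem \ref{thm:curv}]
Suppose that the estimate fails for some $n,\delta,\Theta$. Then there are immersions $X_j$ and compact balls $\overline B_{R_j}(p_j)$ satisfying the hypotheses, with $R_j\abs{\mathbf B_j}(p_j)\to\infty$. Let $q_j$ maximize
\begin{align*}
\left(R_j-\dist(p_j,\cdot)\right)\abs{\mathbf B_j}
\end{align*}
on $\overline B_{R_j}(p_j)$. Translate $X_j(q_j)$ to the origin and dilate so that $\abs{\mathbf B_j}(q_j)=1$. Then $\abs{\mathbf B_j}\leq2$ on compact balls about $q_j$ whose radii tend to infinity.

In the limit we get a complete immersion $M_\infty$ of constant mean curvature $H_\infty$, with $\abs{\mathbf B}\leq2$ everywhere and $\abs{\mathbf B}=1$ at the base point. It satisfies $r\geq\delta$ and has a bounded longitude $\varphi$. By Theorem \ref{thm:longitude}, $H_\infty\neq0$.

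Now choose points $x_j\in M_\infty$ with $\varphi(x_j)\to\inf\varphi$, and take a second limit with these base points, without dilating. We obtain a complete immersion with mean curvature $H_\infty$ and $r\geq\delta$, whose longitude attains its minimum. By \eqref{eq:long} and the strong maximum principle this longitude is constant. By Lemma \ref{lem:eq} the immersion is a hyperplane, which contradicts $H_\infty\neq0$.
\end{proof}

\begin{cor}\label{cor:cmc}
Let $X:M^n\to\R^{n+1}$ be a complete immersion of constant mean curvature which is not a hyperplane. Then the closure of its Gauss image meets every closed half-equator of $\Sp^n$.
\end{cor}

\begin{proof}
Otherwise, after a rotation, Theorem \ref{thm:curv} applies with some $\delta>0$ and $\Theta=2\pi$, for all $p$ and $R$. Letting $R\to\infty$ gives $\mathbf B\equiv0$.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} does not extend to translating solitons, although their Gauss maps are harmonic for a weighted Laplacian. The product of a grim reaper in the $(s,h)$-plane with $\R^{n-1}$ is complete and nonflat. It has $r\equiv1$ and a longitude of oscillation $\pi$.
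\end{rem}

\end{document}
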